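\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times,hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Embedded hypersurfaces with prescribed mean curvature]{Existence of embedded hypersurfaces with prescribed mean curvature in all dimensions}
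\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on any closed Riemannian manifold of dimension at least three, every function $h$ in an open dense subset of $C^\infty(M)$ is the mean curvature of a closed embedded hypersurface, smooth outside a set of codimension seven. The metric is fixed and $h$ may change sign. In this generality the known solutions were only almost embedded.

In dimensions three to seven we also prove that, for every smooth $h$, all but finitely many of the functions $h+t$, $t\in\R$, have a smooth embedded solution. The proofs use a discrete mountain pass argument in place of the Almgren--Pitts theory.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $h$ be a smooth function on a closed Riemannian manifold $M^{n+1}$. The prescribed mean curvature (PMC) problem asks for a closed hypersurface $\Si$ with $H_\Si=h|_\Si$. When $\Si$ bounds a region $\Om$, this is the Euler--Lagrange equation of
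\begin{equation}
\A^h(\Om)=\operatorname{Area}(\partial\Om)-\int_\Om h .
\end{equation}
Zhou and Zhu \cite{ZZ20} solved the problem for $3\le n+1\le 7$ and an open dense set of functions $h$. Their solution is \emph{almost embedded}: it is immersed, and two of its sheets may touch along a set of dimension up to $n-1$. The maximum principle does not exclude this, because sheets with opposite orientations solve different equations.

In this article we remove the touching set, and we do so in every dimension. Call a set of finite perimeter $\Om\ne\emptyset,M$ an \emph{embedded $h$-boundary} if it is a critical point of $\A^h$ under ambient isotopies and has the following regularity. Outside a closed set of Hausdorff dimension at most $n-7$, which is empty if $n\le6$, the boundary $\partial\Om$ is a smooth embedded hypersurface with mean curvature $h$ for the outward normal.

\begin{theorem}\label{T:A}
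Let $(M^{n+1},g)$ be a closed Riemannian manifold with $n+1\ge3$. There is an open dense set $\mS\subset C^\infty(M)$ such that every $h\in\mS$ admits an embedded $h$-boundary.
\end{theorem}

This is the regularity that Schoen and Simon \cite{SS81} obtained for min-max minimal hypersurfaces. For $3\le n+1\le7$ it gives \cite[Theorem 0.1]{ZZ20} with ``embedded'' in place of ``almost embedded''. In that range the exceptional functions are very rare.

\begin{theorem}\label{T:B}
Let $3\le n+1\le7$ and let $h\in C^\infty(M)$ be arbitrary. For all but finitely many $t\in\R$, there is a smooth, closed, embedded, two-sided hypersurface in $M$ with mean curvature $h+t$.
\end{theorem}

Under an explicit curvature condition no perturbation is needed in any dimension, and the solution has a minimizing property.

\begin{theorem}\label{T:C}
Let $n+1\ge3$, and suppose that
\begin{equation}\label{E:curv}
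\Ric(v,v)+\frac{h(x)^2}{n}+\langle\nabla h(x),v\rangle>0\qquad\text{for all $x\in M$ and all unit }v\in T_xM.
\end{equation}
Then there is an embedded $h$-boundary which minimizes $\A^h$ in every ball of some fixed radius.
\end{theorem}

The existence theory for almost embedded solutions is by now complete. It began with the constant case \cite{ZZ19}, which Dey \cite{Dey} extended to all dimensions. Bellettini and Wickramasekera \cite{BW20} treated nonnegative Lipschitz functions in all dimensions. Recently Chambers, Dey, Liokumovich, Zhou and Zhu \cite{CDLZZ} obtained, for every smooth $h$ and in every dimension, a solution that is almost embedded outside a set of dimension at most $n-7$.

Less is known about embeddedness. White's transversality theorem \cite{White} excludes touching for \emph{smooth} solutions after a generic change of the metric. It yields embedded solutions for a dense set of pairs $(g,h)$ when $n+1\le7$; see Zhou \cite{Zhou20} and Stryker \cite{Stryker}. That argument applies the Sard--Smale theorem on a manifold of smooth immersions, so it does not reach singular solutions. The closest result in higher dimensions is due to Bellettini and Workman \cite{BWo}, who proved embeddedness for constant $h$ when $\Ric>0$; see also \cite{BMS} for local minimality near isolated singularities in that setting. Theorem \ref{T:C} contains their existence statement. To our knowledge, Theorem \ref{T:A} is the first existence result for embedded solutions in higher dimensions that covers a dense set of prescribing functions, and it assumes nothing about the curvature.

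We fall short of two natural statements. We do not prove that \emph{every} smooth $h$ has an embedded solution. Nor do we prove that the singular set is generically empty for $8\le n+1\le 11$, as is known for area minimizers \cite{CMSW}.

\subsection{Min-max procedure}

Fix a small $r>0$. We allow a set to be changed in an arbitrary way inside one ball of radius less than $r$, and we call this an \emph{$r$-move}. A set that no $r$-move improves is an \emph{$r$-minimizer}. Such a set need not be stable: a smooth embedded $h$-boundary of any Morse index is an $r$-minimizer for small $r$. By the regularity theory for minimizers, every $r$-minimizer other than $\emptyset$ and $M$ is an embedded $h$-boundary. So we may assume that there is none.

Let $c_r$ be the mountain pass value of $\A^h$ over finite chains of $r$-moves from $\emptyset$ to $M$. Under our assumption the sublevel set $\{\A^h<c_r\}$ splits into two basins, one closed under taking subsets and the other under taking supersets. We find a set in each basin such that the two agree outside three balls of radius $r$ and are local minimizers there. As $r\to0$ they converge to a \emph{stable} almost embedded solution. This leads quickly to Theorems \ref{T:B} and \ref{T:C}.

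For Theorem \ref{T:A} we must deal with a stable limit $\partial\Om$ that may be singular and may touch itself. At a touching point one can open a neck and gain a definite amount of energy without crossing any barrier. This gain pays for any small modification elsewhere, including near the singular set. It forces $\Om$ to be minimizing on one side, and a small perturbation of $h$ then traps a minimizer. Let $\mS_0\subset C^\infty(M)$ be the open dense set of \cite{ZZ20}, recalled in Section \ref{S:stable}. The precise result is the following.

\begin{theorem}\label{T:D}
Let $n+1\geq 3$ and $h\in\mS_0$. Then either there is an embedded $h$-boundary, or every neighborhood of $h$ in $C^\infty(M)$ contains a nonempty open set of functions $f$ for which $\A^f$ has, for some $r>0$, an $r$-minimizer other than $\emptyset$ and $M$.
\end{theorem}

Several ideas here have earlier sources. Playing disjoint deformations against each other is the combinatorial argument of Almgren and Pitts \cite{Pitts,CD}. The use of unions and intersections follows the nested sweepouts of \cite{CL,CLS}, and building a better sweepout through a given solution follows \cite{MR}. Opening a neck to lower a sweepout is the idea of the catenoid estimate \cite{KMN}, and it was applied to touching points in \cite{BWo}.

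\subsection{Outline of the paper}

Section \ref{S:notation} fixes notation. Section \ref{S:prelim} contains the cut-and-paste lemmas, and Section \ref{S:stable} recalls the facts we need about stable PMC hypersurfaces. In Section \ref{S:minmax} we carry out the min-max construction and prove Theorem \ref{T:C}. In Section \ref{S:limit} we pass to the limit and prove Theorem \ref{T:B}. In Section \ref{S:touching} we study touching points and prove Theorems \ref{T:D} and \ref{T:A}.

\section{Notation}\label{S:notation}

Throughout, $(M^{n+1},g)$ is closed and connected, $n\ge2$, and $h\in C^\infty(M)$. Open geodesic balls are written $B_r(x)$. We let $\C(M)$ be the space of sets of finite perimeter, with the $L^1$ topology. Equalities and inclusions in $\C(M)$ are understood up to null sets, and $E$ is \emph{nontrivial} if $E\ne\emptyset,M$. The perimeter of $E$ in $U$ is $P(E;U)$, and $P(E)=P(E;M)$. The support of the perimeter measure is $\partial E$, and $|\partial E|$ is the associated varifold. We refer to \cite{Maggi,Simon} for background.

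We write $\A(E)=\A^h(E)=P(E)-\int_Eh$. This functional is lower semicontinuous, has compact sublevel sets, and satisfies
\begin{equation}\label{E:sub}
\A(E\cap F)+\A(E\cup F)\le\A(E)+\A(F).
\end{equation}
Since $\A^h(M\setminus E)=\A^{-h}(E)-\int_Mh$, every statement below has a dual, obtained by replacing sets by their complements and $h$ by $-h$.

\begin{definition}
A set $F$ is an \emph{$r$-move} of $E$ if $E\triangle F$ lies in a ball of radius less than $r$. An \emph{$r$-chain} is a finite sequence in $\C(M)$ in which each term is an $r$-move of the previous one. Its \emph{height} is the largest value of $\A$ on its terms. A set $E$ is
\begin{itemize}
\item an \emph{$r$-minimizer} if $\A(E)\le\A(F)$ for every $r$-move $F$ of $E$;
\item an \emph{$r$-supersolution} if this holds for every $r$-move $F\supset E$;
\item an \emph{$r$-subsolution} if this holds for every $r$-move $F\subset E$.
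\end{itemize}
\end{definition}

Round spheres have positive mean curvature for the outward normal. An immersed hypersurface with unit normal $\nu$ and mean curvature $h$ is \emph{stable} if
\begin{equation}\label{E:stab}
\int\big(|A|^2+\Ric(\nu,\nu)+\partial_\nu h\big)\phi^2\le\int|\nabla\phi|^2
\end{equation}
for all compactly supported functions $\phi$ on the domain of the immersion.

We fix $r_0>0$ much smaller than the injectivity radius, and shrink it once more in Section \ref{S:minmax}. Unless stated otherwise, constants depend only on $(M,g)$ and $h$.

\section{Preliminaries}\label{S:prelim}

\subsection{Regularity of minimizers}

We use the following classical result; see \cite[Part III]{Maggi}, \cite{Morgan} and \cite[Theorem 2.2]{ZZ20}.

\begin{theorem}\label{T:reg}
Suppose that $E$ minimizes $\A^h$ under compactly supported changes in an open set $U$. Then, outside a relatively closed set of dimension at most $n-7$ (empty if $n\le6$), $\partial E\cap U$ is a smooth embedded hypersurface with mean curvature $h$. If such minimizers $E_j$ converge to $E$ in $L^1$, then $\partial E_j\to\partial E$ smoothly, with multiplicity one, near each regular point of $\partial E$ in $U$.
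\end{theorem}

In particular, every nontrivial $r$-minimizer is an embedded $h$-boundary.

\subsection{Cutting, pasting and interpolating}

\begin{lemma}\label{L:paste}
Let $E_j\to E$ in $\C(M)$. Let $K$ be a compact subset of an open set $U$, and let $F\in\C(M)$ satisfy $F\triangle E\subset K$. After passing to a subsequence, there is an open set $U'$ with $K\subset U'\Subset U$ such that the sets $F_j=(F\cap U')\cup(E_j\setminus U')$ satisfy
\begin{equation}\label{E:paste}
\A(F_j)-\A(E_j)=\A(F)-\A(E)-\big(P(E_j;U')-P(E;U')\big)+o(1).
\end{equation}
In particular, $\limsup\big(\A(F_j)-\A(E_j)\big)\le\A(F)-\A(E)$.
\end{lemma}

\begin{proof}
Take $\varphi\in C_c^\infty(U)$ with $\varphi=1$ near $K$, and let $U'=\{\varphi>s\}$. By the coarea formula we can choose a subsequence and a regular value $s\in(0,1)$ with two properties. None of the perimeter measures of $E,F,E_j$ charges $\partial U'$, and $\mH^n(\partial U'\cap(E_j\triangle E))\to0$. Then $P(F_j)=P(F;U')+P(E_j;M\setminus U')+o(1)$, which gives (\ref{E:paste}). The last assertion follows from lower semicontinuity in $U'$.
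\end{proof}

It is important that the constants in the next lemma do not depend on $r$.

\begin{lemma}[Interpolation]\label{L:interp}
Let $E,F\in\C(M)$, $m=\max\{\A(E),\A(F)\}$ and $r>0$.
\begin{itemize}
\item[(a)] If $E\triangle F$ lies in a ball of radius $\rho\le r_0$, then $E$ and $F$ are joined by an $r$-chain of height at most $m+C\rho^n$.
\item[(b)] For every $\ep>0$ there is $\kappa(\ep)>0$, independent of $E$, $F$ and $r$, with the following property. If $\vol(E\triangle F)\le\kappa(\ep)$, then $E$ and $F$ are joined by an $r$-chain of height at most $m+\ep$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) In normal coordinates the ball lies in a cube $Q$ of side $2\rho$. Divide $Q$ into equal cubes of diameter less than $r/2$ and order them lexicographically. The union $K_i$ of the first $i$ cubes consists of at most $n+1$ boxes, so $P(K_i)\le C\rho^n$. Hence $\A(E\setminus K_i)\le\A(E)+C\rho^n$, and likewise for $F$. The sets $E\setminus K_i$ lead from $E$ to $E\setminus Q=F\setminus Q$, and the sets $F\setminus K_i$, in reverse order, lead on to $F$.

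(b) Fix $\rho\le r_0$ so that the error in (a) is at most $\ep/2$, and cover $M$ by balls $B_{\rho/2}(y_l)$, $1\le l\le N$. Suppose that $\vol(E\triangle F)\le\kappa$. Choose concentric balls $B^l$ with radii in $(\rho/2,\rho)$ such that $\partial B^l$ is not charged by the perimeter measures of $E$ and $F$, and $\mH^n(\partial B^l\cap(E\triangle F))\le 4\kappa/\rho$. Put $Q_l=B^l\setminus\bigcup_{i<l}B^i$ and
\[
a_l=P(F;Q_l)-P(E;Q_l)-\int_{Q_l}h\,(1_F-1_E).
\]
Then $\sum_l a_l=\A(F)-\A(E)$. Replace $E$ by $F$ in one cell $Q_l$ at a time, treating first the cells with $a_l\le0$. Every partial sum of the $a_l$ is then at most $\max\{0,\A(F)-\A(E)\}$. So every intermediate set has $\A\le m+4N\kappa/\rho$. Take $\kappa=\ep\rho/8N$ and apply (a) to each step.
\end{proof}

\subsection{Subsolutions and supersolutions}

\begin{lemma}\label{L:sandwich}
Let $S\ne\emptyset$ be an $r$-subsolution and $G\ne M$ an $r$-supersolution. If $S\subset G$, then there is a nontrivial $r$-minimizer.
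\end{lemma}

\begin{proof}
Let $E$ minimize $\A$ among the sets with $S\subset E\subset G$, and let $F$ be an $r$-move of $E$. Then $F\cap S$ is an $r$-move of $S$, so $\A(F\cap S)\ge\A(S)$. By (\ref{E:sub}), $\A(F\cup S)\le\A(F)$. In the same way $\A((F\cup S)\cap G)\le\A(F\cup S)$. The set $(F\cup S)\cap G$ lies between $S$ and $G$, so $\A(E)\le\A(F)$.
\end{proof}

\begin{lemma}\label{L:descent}
For every $E\in\C(M)$ there is an increasing sequence $E=E_0\subset E_1\subset\cdots$ of successive $r$-moves, along which $\A$ does not increase, converging to an $r$-supersolution $E^\uparrow$. Dually, there is such a decreasing sequence converging to an $r$-subsolution $E^\downarrow$.
\end{lemma}

\begin{proof}
Let $\gamma_j\ge0$ be the supremum of $\A(E_j)-\A(F)$ over the $r$-moves $F\supset E_j$. Choose such a move $E_{j+1}$ that gains at least $\gamma_j/2$. As $\A$ is bounded below, $\gamma_j\to0$. Let $E^\uparrow=\bigcup E_j$, and let $F\supset E^\uparrow$ be an $r$-move. Apply Lemma \ref{L:paste} with $U$ a ball of radius less than $r$. The resulting sets $F_j\supset E_j$ are $r$-moves of $E_j$, so $\A(F)-\A(E^\uparrow)\ge\lim(-\gamma_j)=0$.
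\end{proof}

\section{Stable PMC hypersurfaces}\label{S:stable}

\subsection{Compactness}

We quote two results. The first is the sheeting and compactness theorem of Schoen and Simon \cite{SS81}. Its version for prescribed mean curvature is due to Bellettini and Wickramasekera \cite{BW19}; see also \cite[Section 2]{CDLZZ}.

\begin{theorem}\label{T:compact}
Let $U\subset M$ be open. Let $E_k$ be sets of uniformly bounded perimeter, each of which minimizes $\A^h$ in some ball about every point of $U$. Suppose that the regular part of each $\partial E_k\cap U$ is stable. Then a subsequence of $|\partial E_k|$ converges in $U$ to an integral varifold $V$, and there is a relatively closed set $Z\subset\spt\|V\|\cap U$ with the following properties. It has dimension at most $n-7$ and is empty if $n\le6$. Near each point of $\spt\|V\|\setminus Z$, the hypersurfaces $\partial E_k$ are, for large $k$, unions of a fixed number of disjoint graphs that converge smoothly.
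\end{theorem}

The second is the curvature estimate of \cite{SSY,SS81}, stated for prescribed mean curvature in \cite[Theorem 3.6]{ZZ20}. An immersion is almost embedded if, near each point of its image, its sheets are ordered graphs.

\begin{theorem}\label{T:curv}
Let $2\le n\le6$ and $\rho\le r_0$. Let $\Ga$ be a stable, almost embedded hypersurface with mean curvature $h$, without boundary in $B_\rho(x)$ and of area at most $\Lambda\rho^n$ there. Then $|A|\le C/\rho$ in $B_{\rho/2}(x)$, where $C$ depends only on $M$, $\Lambda$ and a bound for $\|h\|_{C^2}$.
\end{theorem}

\subsection{A hypothesis on the zero set}

Let $\mS_0$ be the set of Morse functions $h$ for which $0$ is a regular value and the mean curvature of $\{h=0\}$ does not vanish to infinite order at any point. By \cite[Proposition 0.2]{ZZ20}, the set $\mS_0$ is open and dense in $C^\infty(M)$.

\begin{lemma}\label{L:sheets}
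Let $h\in\mS_0$. In a coordinate chart, let $u_1\le\dots\le u_m$ be smooth graphs over a ball, all passing through one point. Suppose that they have mean curvature $h$ with respect to normals that point alternately up and down. Then $m\le2$, and if $m=2$ the set $\{u_1=u_2\}$ has measure zero.
\end{lemma}

\begin{proof}
Suppose that $\{u_1=u_2\}$ has positive measure. At almost every point of this set the two graphs have the same $2$-jet, so both $h$ and their mean curvature vanish. Thus the first graph meets $\{h=0\}$ in a set of positive measure on which it has zero mean curvature. Comparing $2$-jets again, the mean curvature of $\{h=0\}$ vanishes on a set of positive measure. At a density point of that set it vanishes to infinite order, which contradicts $h\in\mS_0$.

If $m\ge3$, then $u_1$ and $u_3$ are ordered solutions of the same equation and agree at a point. The strong maximum principle gives $u_1=u_2=u_3$, which we have just excluded.
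\end{proof}

\section{The discrete min-max construction}\label{S:minmax}

\subsection{Widths and basins}

For $0<r\le r_0$, let $c_r$ be the infimum of the heights of $r$-chains from $\emptyset$ to $M$. It is finite, since $M$ is a finite union of small balls, and it does not decrease as $r$ decreases. By Lemma \ref{L:interp}(a), $c_r\le c_{r_0}+Cr_0^n$. So the limit
\[
W=\lim_{r\to0}c_r
\]
is finite.

By the isoperimetric inequality for small volumes, there are $v_0,a>0$ such that $\A(E)\ge a$ when $v_0\le\vol(E)\le2v_0$, and $\A(E)\ge\A(M)+a$ when $v_0\le\vol(M\setminus E)\le2v_0$. Shrink $r_0$ so that all balls of radius $r_0$ have volume less than $v_0$. Every $r$-chain from $\emptyset$ to $M$ then meets both ranges of volume, so
\begin{equation}\label{E:width}
W\ge c_r>\max\{\A(\emptyset),\A(M)\}.
\end{equation}

Let $X^-_r$ and $X^+_r$ be the collections of sets joined to $\emptyset$ and to $M$, respectively, by an $r$-chain of height less than $c_r$. They are disjoint by the definition of $c_r$.

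\begin{proposition}\label{P:basins}
Suppose that there is no nontrivial $r$-minimizer. Then:
\begin{itemize}
\item[(i)] $X_r^-\cup X_r^+=\{\A<c_r\}$.
\item[(ii)] Every $E\in X_r^-$ is contained in an $r$-supersolution $G\ne M$.
\item[(iii)] Let $\A(F)<c_r$. If $F$ is contained in a member of $X_r^-$, then $F\in X_r^-$. If $F$ contains a member of $X_r^+$, then $F\in X_r^+$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\A(E)<c_r$. If $E^\uparrow=M$, then Lemma \ref{L:descent}, Lemma \ref{L:interp}(b) and (\ref{E:width}) show that $E\in X_r^+$. If $E$ lies in an $r$-supersolution $G\ne M$, for instance if $E^\uparrow\ne M$, then $E^\downarrow=\emptyset$ by Lemma \ref{L:sandwich}. Hence $E\in X_r^-$, in the same way. This proves (i), and (ii) with $G=E^\uparrow$. Together with (ii) it proves the first half of (iii). The second half is dual.
\end{proof}

\subsection{Minimizing outside three balls}

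\begin{proposition}\label{P:three}
Let $r<r_0$, and suppose that there is no nontrivial $r$-minimizer. Then there are points $x_1,x_2,x_3\in M$, sets $E^\pm\in X_r^\pm$ and a number $\kappa>0$ with the following properties. Write $D_\rho=\bigcup_lB_\rho(x_l)$ and $U=M\setminus\overline{D_r}$.
\begin{itemize}
\item[(i)] $E^+$ and $E^-$ agree in $U$.
\item[(ii)] $\A(E^-)\le\A(F)$ whenever $F\triangle E^-\Subset U$ and $\vol(F\triangle E^-)\le\kappa$.
\item[(iii)] $\A(E^\pm)\ge c_r-Cr^n$, and $P(E^\pm;D_\rho)\le C\rho^n$ for $r<\rho\le r_0$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $c=c_r$ and $X^\pm=X_r^\pm$.

\smallskip
\noindent\textbf{Step 1.} \emph{There is $\de>0$, with $c-\de>\max\{\A(\emptyset),\A(M)\}$, such that every $E$ with $|\A(E)-c|\le\de$ has an $r$-move that lowers $\A$ by more than $2\de$.}

Otherwise there are sets $E_j\to E$ with $\A(E_j)\to c$, which no $r$-move improves by more than $o(1)$. By Lemma \ref{L:paste}, $E$ is an $r$-minimizer, so it is trivial. Now apply (\ref{E:paste}) with $F=E$, $K=\overline{B_{r/2}(x)}$ and $U=B_{3r/4}(x)$. It gives $P(E_j;B_{r/2}(x))\to0$ along a subsequence. Finitely many such balls cover $M$, so $P(E_j)\to0$ along a subsequence. Then $c=\A(E)$, contrary to (\ref{E:width}).

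\smallskip
\noindent\textbf{Step 2.} \emph{Construction of $E^\pm$.}

For $j>1/\de$, take an $r$-chain from $\emptyset$ to $M$ of height less than $c+1/j$. To each term attach an $r$-move of it with $\A<c-\de$. This is the term itself if its energy is already below $c-\de$, and otherwise it is given by Step 1. Each attached set lies in $X^-$ or in $X^+$. The first is $\emptyset$ and the last is $M$, so two consecutive ones lie in $X^-$ and $X^+$, respectively. We obtain an $r$-chain
\[
C_j^0,\ C_j^1,\ C_j^2,\ C_j^3
\]
of height less than $c+1/j$, with $C_j^0\in X^-$, $C_j^3\in X^+$ and $\A(C_j^0),\A(C_j^3)<c-\de$. These four sets agree outside three balls of radius $r$.

Pass to a subsequence along which the centers converge to $x_1,x_2,x_3$, while $C_j^0\to E^-$ and $C_j^3\to E^+$. Then (i) holds and $\A(E^\pm)\le c-\de$. By Lemma \ref{L:interp}(b), $E^\pm\in X^\pm$.

\smallskip
\noindent\textbf{Step 3.} \emph{Proof of (ii).}

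Let $\kappa=\frac12\kappa(\de/2)$, in the notation of Lemma \ref{L:interp}(b). Suppose that a set $F$ as in (ii) has $\A(F)=\A(E^-)-2\gamma$ with $\gamma>0$. Let $U'\Subset U$ be given by Lemma \ref{L:paste} for the sequence $C_j^0$, and put
\[
\widehat C_j^{\,i}=(F\cap U')\cup(C_j^i\setminus U'),\qquad i=0,1,2,3.
\]
For large $j$ the four sets $C_j^i$ agree near $\overline{U'}$. Hence $\A(\widehat C_j^{\,i})-\A(C_j^i)$ does not depend on $i$, and it is at most $-\gamma$. So the sets $\widehat C_j^{\,i}$ form an $r$-chain of height less than $c$ when $j$ is large.

We also have $\vol(\widehat C_j^{\,i}\triangle C_j^i)\le2\kappa$ for large $j$. For $i=0$ and $i=3$, Lemma \ref{L:interp}(b) therefore joins $C_j^i$ to $\widehat C_j^{\,i}$ with height at most $c-\de/2$. This joins $X^-$ to $X^+$ below $c$, which is impossible.

\smallskip
\noindent\textbf{Step 4.} \emph{Proof of (iii).}

Fix a sign and let $b=\A(E^\pm)-P(E^\pm;D_\rho)$. Start from $E'=E^-\setminus D_\rho$ and add the three balls $B_\rho(x_l)$ one at a time, ending at $E''=E^+\cup D_\rho$. All four sets have $\A\le b+C\rho^n$. By Lemma \ref{L:interp}(a), $E'$ and $E''$ are joined by an $r$-chain of height at most $b+C'\rho^n$.

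If this number were less than $c$, Proposition \ref{P:basins}(iii) would give $E'\in X^-$ and $E''\in X^+$, a contradiction. Hence
\[
\A(E^\pm)-P(E^\pm;D_\rho)\ge c-C'\rho^n.
\]
Since $\A(E^\pm)<c$, the second inequality in (iii) follows. Letting $\rho\downarrow r$ gives the first.
\end{proof}

By (ii), the set $E^-$ minimizes $\A$ in a small ball about each point of $U$, so Theorem \ref{T:reg} applies to it. Also by (ii), $E^-$ is a critical point of $\A$ in $U$, and the regular part of $\partial E^-\cap U$ is stable.

\begin{proof}[Proof of Theorem \ref{T:C}]
Suppose that there is no nontrivial $r$-minimizer for any $r$, and let $E_r=E^-$ be given by Proposition \ref{P:three}. Then $\A(E_r)\to W$ as $r\to0$. By (\ref{E:width}) and the isoperimetric inequality, $P(E_r)\ge a_0>0$ for all small $r$.

Let $\lambda>0$ be the minimum of the left side of (\ref{E:curv}). Since $|A|^2\ge h^2/n$, stability gives
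\[
\lambda\int_{\partial E_r}\phi^2\le\int_{\partial E_r}|\nabla\phi|^2 .
\]
This holds for every Lipschitz function $\phi$ with compact support in $U$, because the singular set has zero $\mH^{n-2}$ measure and hence zero capacity.

Take $r<\rho^2$, and let $\phi$ be the logarithmic cutoff that vanishes on $D_{\rho^2}$ and equals $1$ outside $D_\rho$. Proposition \ref{P:three}(iii) gives $\lambda(a_0-C\rho^n)\le C/|\log\rho|$. This is false for small $\rho$.
\end{proof}

\section{Regularity of the min-max limit}\label{S:limit}

\subsection{The limit}\label{SS:limit}

Assume that there is no nontrivial $r$-minimizer for any $r>0$. Choose $r_k\to0$, write $X_k^\pm=X_{r_k}^\pm$, and let $E_k^\pm\in X_k^\pm$ be given by Proposition \ref{P:three}. After passing to a subsequence, the three centers converge to points $p_1,p_2,p_3$, both $E_k^+$ and $E_k^-$ converge to a set $\Om$, and $|\partial E_k^-|$ converges to a varifold $V$. By Proposition \ref{P:three}(i) and (iii), $|\partial E_k^+|\to V$ as well, and
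\begin{equation}\label{E:limit}
\|V\|(M)-\int_\Om h=W,\qquad\|V\|(B_\rho(p_l))\le C\rho^n .
\end{equation}
If $V=0$ then $\Om$ is trivial, which contradicts (\ref{E:width}). So $V\ne0$.

Passing to the limit in the first variation formula gives
\begin{equation}\label{E:first}
\de V(X)=\int_\Om\Div(hX),\qquad|\de V(X)|\le\sup|h|\int|X|\,d\|V\|
\end{equation}
for vector fields $X$ supported away from the $p_l$. By (\ref{E:limit}) and a cutoff, (\ref{E:first}) holds for all $X$. By the monotonicity formula, $\partial E_k^\pm\to\spt\|V\|$ in the local Hausdorff sense on $M\setminus\{p_1,p_2,p_3\}$.

\begin{proposition}\label{P:limit}
There is a closed set $Z\subset\spt\|V\|$ of dimension at most $n-7$, empty if $n\le6$, such that each $q\in\spt\|V\|\setminus Z$ has a coordinate neighborhood with the following description. There $V$ is the sum of smooth graphs $u_1\le\dots\le u_m$ through $q$, and $\Om$ is the union of alternate layers cut out by them. The graphs have mean curvature $h$ for normals that point alternately up and down. Away from the $p_l$ they are smooth limits of disjoint graphs in $\partial E_k^-$, and their normals are the limits of the outward normals.
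\end{proposition}

\begin{proof}
Away from the $p_l$ this is Theorem \ref{T:compact}; the normals alternate because $\partial E_k^-$ is a boundary. If $n\ge7$, we add to $Z$ those $p_l$ that lie in $\spt\|V\|$.

If $n\le6$, each $p=p_l\in\spt\|V\|$ is a removable singularity. The argument is that of \cite[proof of Theorem 7.1, Step 4]{ZZ20}, and we recall it. By (\ref{E:first}), $V$ has tangent cones at $p$. By Theorem \ref{T:curv} and Proposition \ref{P:three}(iii), each of them is, away from the origin, a smooth limit of rescalings of the embedded stable hypersurfaces $\partial E_k^-$. The maximum principle shows that its link is smooth and embedded, and the cone is stable. By Simons' theorem \cite{Simons} it is a hyperplane, with multiplicity $m$ equal to the density of $V$ at $p$.

So for each small $\rho$ and all large $k$, the set $\partial E_k^-\cap(B_{2\rho}(p)\setminus B_\rho(p))$ consists of $m$ disjoint graphs of small slope over a hyperplane. Embeddedness excludes multivalued graphs. The limits of these graphs fit together into $m$ ordered punctured discs. Each disc has bounded mean curvature and density one at $p$. By Allard's theorem \cite[Section 24]{Simon} and elliptic regularity, it extends smoothly across $p$. The extended discs are ordered, so they have a common tangent plane at $p$.
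\end{proof}

\subsection{Dimensions three to seven}

\begin{proof}[Proof of Theorem \ref{T:B}]
Call $t$ \emph{bad} if the conclusion fails for $h+t$. For large $|t|$ the function $h+t$ satisfies (\ref{E:curv}), so the bad values form a bounded set.

\smallskip
\noindent\textbf{Step 1.} \emph{A stable immersion for each bad value.}

If $t$ is bad, Section \ref{SS:limit} applies to $h+t$. Consider the set of pairs $(x,\nu)$ in the unit tangent bundle such that $x$ lies on a sheet from Proposition \ref{P:limit} with normal $\nu$ at $x$. Two ordered sheets through $x$ with the same normal coincide near $x$, by the strong maximum principle. So this set is a closed $n$-dimensional submanifold. Let $\Ga$ be one of its components. The projection $\iota:\Ga\to M$ is an almost embedded immersion with mean curvature $h+t$. By (\ref{E:limit}), its area is bounded independently of the bad value $t$. It has three further properties.

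(a) \emph{It is stable.} Let $\phi$ be a smooth function on the unit tangent bundle that vanishes near the other components and over a neighborhood of the $p_l$. Apply (\ref{E:stab}) on $\partial E_k^-$ to $\phi(x,\nu_k(x))$, where $\nu_k$ is the outward normal. The number of sheets that converge to $\Ga$ is constant, so in the limit we get (\ref{E:stab}) on $\Ga$. The restriction on $\phi$ near the $p_l$ can be dropped, since points have zero capacity.

(b) \emph{If two pieces of $\iota(\Ga)$ are graphs over the same ball in a chart, their difference does not change sign.} Otherwise, join a point where it is positive to a point where it is negative by an arc that avoids the projections of the $p_l$. Over a thin neighborhood of the arc, both pieces are limits of graphs contained in $\partial E_k^-$. These graphs would meet without being equal, which contradicts the embeddedness of $\partial E_k^-$.

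(c) \emph{There are $a,b\in\Ga$ with $\iota(a)=\iota(b)$ and $\nu(a)=-\nu(b)$.} Indeed, $\iota$ is not injective since $t$ is bad, and all sheets through a point are tangent.

\smallskip
\noindent\textbf{Step 2.} \emph{The bad values do not accumulate.}

Suppose that $t_j\to t$ are bad, with $t_j\ne t$, and let $\iota_j$ be the corresponding immersions. By Theorem \ref{T:curv} and elliptic estimates, a subsequence converges smoothly, after reparametrization, to a stable immersion $\iota$ of a closed connected manifold with mean curvature $h+t$. We may write $\iota_j=\exp_\iota(u_j\nu)$ with $u_j\to0$ smoothly.

Divide $u_j$ and $t_j-t$ by $\sup|u_j|+|t_j-t|$. Along a subsequence they converge to a function $u\not\equiv0$ and a constant $\tau$ with
\[
-\Delta u-\big(|A|^2+\Ric(\nu,\nu)+\partial_\nu h\big)u=\tau .
\]
We claim that $u$ has no zeros. Changing signs if necessary, suppose that $\tau\ge0$. Testing the equation with the negative part $u^-$ shows that the stability form of $u^-$ is nonpositive. So $u^-$ is either zero or a first eigenfunction. In the second case $u<0$. In the first case $u>0$ by the strong maximum principle. Hence $u_j$ has a strict sign for large $j$.

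Let the points given by (c) for $\iota_j$ converge to $a$ and $b$. The pieces of $\iota$ near $a$ and $b$ are graphs over a common ball and have opposite normals. Let $d$ be their difference, and let $d_j$ be the difference of the corresponding graphs of $\iota_j$. Both $d$ and $d_j$ have a zero in the ball. Since $u_j$ has a strict sign and the normals are opposite, $d_j-d$ has a strict sign. After passing to a subsequence and exchanging $a$ and $b$ if needed, we have $d_j>d$.

Then $d_j$ is positive at the zero of $d$, so $d_j\ge0$ by (b). In the limit $d\ge0$. But now $d_j>d\ge0$ everywhere, although $d_j$ has a zero. This contradiction proves the theorem.
\end{proof}

\section{Removing the touching set}\label{S:touching}

We return to arbitrary $n\ge2$. The comparison used for Theorem \ref{T:B} is no longer available, because we have no control on the difference of two solutions near their singular sets. We use the basins instead.

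Let $h\in\mS_0$. If there is a nontrivial $r$-minimizer for some $r$, the first alternative of Theorem \ref{T:D} holds. So assume that there is none, and keep the notation of Section \ref{SS:limit}. By Lemma \ref{L:sheets}, we have $m\le2$ in Proposition \ref{P:limit}, and two sheets meet only in a null set. Also $\|V\|(Z)=0$. Therefore $V=|\partial\Om|$, and (\ref{E:limit}) becomes
\begin{equation}\label{E:level}
\A(\Om)=W .
\end{equation}
We represent $\Om$ by a union of components of $M\setminus\partial\Om$.

If $m=1$ at every point of $\partial\Om\setminus Z$, then $\Om$ is an embedded $h$-boundary, by (\ref{E:first}). So suppose that $m=2$ at some point $q\notin Z$. Near $q$, the set $\Om$ is either the layer between the two sheets or its complement. By duality we may assume the latter. Thus, in normal coordinates $(x,z)\in\R^n\times\R$ centered at $q$,
\[
\Om=\Om_1\cup\Om_2,\qquad\Om_1=\{z<u_1(x)\},\quad\Om_2=\{z>u_2(x)\},
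\]
where $u_1\le u_2$, $u_i(x)=O(|x|^2)$, and $u_1<u_2$ almost everywhere.

We shall use the following consequence of (\ref{E:sub}), (\ref{E:level}) and lower semicontinuity. If $I\subset\Om\subset N$, then
\begin{equation}\label{E:approx}
\limsup_k\A(I\cap E_k^-)\le\A(I),\qquad\limsup_k\A(N\cup E_k^+)\le\A(N).
\end{equation}
Indeed, $\A(I\cap E_k^-)\le\A(I)+\A(E_k^-)-\A(I\cup E_k^-)$, where $\A(E_k^-)\le\A(\Om)$ and $I\cup E_k^-\to\Om$. The second inequality is dual.

\subsection{One-sided minimality}

The sphere $\partial B_s(q)$ meets the layer between the sheets in area $O(s^{n+1})$. The two sheets have total area $(2\omega_n+o(1))s^n$ in $B_s(q)$, where $\omega_n$ is the volume of the unit $n$-ball. So there is $\sigma_0>0$ such that
\begin{equation}\label{E:neck}
\A(\Om\cup B_s(q))<\A(\Om)\qquad\text{for }0<s\le\sigma_0 .
\end{equation}

\begin{lemma}\label{L:pinned}
For each $\sigma\in(0,\sigma_0]$ there is $\kappa>0$ with the following property. If $I\subset\Om$ agrees with $\Om$ in $B_{2\sigma}(q)$ and $\vol(\Om\setminus I)\le\kappa$, then $\A(I)\ge\A(\Om)$.
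\end{lemma}

\begin{proof}
Let $N=\Om\cup B_\sigma(q)$ and write $\A(N)=W-2\beta$, so that $\beta>0$. Let $\kappa=\kappa(\beta)$ be given by Lemma \ref{L:interp}(b). Suppose that a set $I$ as above has $\A(I)=W-2\gamma$ with $\gamma>0$.

Put $I_s=I\cup B_s(q)$ for $0\le s\le\sigma$. This is a continuous path in $\C(M)$, and
\[
\A(I_s)=\A(\Om\cup B_s(q))-2\gamma\le W-2\gamma .
\]
Apply Lemma \ref{L:interp}(b) along a fine partition of $[0,\sigma]$. For every $r$, it joins $I$ to $I_\sigma$ by an $r$-chain of height at most $W-\gamma$. Next, $\A(I_\sigma)\le\A(N)$ and $\vol(N\setminus I_\sigma)\le\kappa$. So $I_\sigma$ is joined to $N$ by an $r$-chain of height at most $W-\beta$. Since $c_{r_k}\to W$, the sets $I$ and $N$ lie in the same basin $X_k^\pm$ for large $k$.

On the other hand, (\ref{E:approx}) and Proposition \ref{P:basins}(iii) give $I\cap E_k^-\in X_k^-$ and $N\cup E_k^+\in X_k^+$ for large $k$. These sets converge to $I$ and to $N$, and their energies stay a fixed amount below $W$. By Lemma \ref{L:interp}(b), whose constant does not depend on $r$, we get $I\in X_k^-$ and $N\in X_k^+$ for large $k$. This is a contradiction.
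\end{proof}

We now remove the constraint near $q$, at the price of an arbitrarily small change in $h$. Choose a smooth function $e_0\ge0$ with $\{e_0>0\}=\Om\setminus\{p_1,p_2,p_3\}$. Let $\chi\ge0$ be a cutoff function in the chart, equal to $1$ near $q$, whose support contains none of the $p_l$ except possibly $q$. Put
\[
e=e_0+\chi\cdot(z-u_1)(z-u_2).
\]
Then $e\in C^\infty(M)$, it vanishes on $\partial\Om$, and $\{e>0\}=\Om\setminus\{p_1,p_2,p_3\}$.

\begin{lemma}\label{L:strict}
Let $\ep>0$ and $h'=h+\ep e$. There is $\kappa>0$ such that $\A^{h'}(I)>\A^{h'}(\Om)$ whenever $I\subset\Om$ and $0<\vol(\Om\setminus I)\le\kappa$.
\end{lemma}

\begin{proof}
Suppose instead that $I_j\subsetneq\Om$, $I_j\to\Om$ and $\A^{h'}(I_j)\le\A^{h'}(\Om)$. We shall modify $I_j$ near $q$ so as to contradict Lemma \ref{L:pinned}.

\smallskip
\noindent\textbf{Step 1.} \emph{We may assume that $\partial I_j$ consists of two graphs near $q$.}

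Both sheets have mean curvature $h'$, since $e$ vanishes on them. Choose a ball $B=B_\rho(q)$ on which $\chi=1$. If $\rho$ is small, each $\Om_i$ is the unique minimizer of $\A^{h'}$ under compactly supported changes in $B$. Indeed, by the implicit function theorem its boundary is a leaf of a foliation, near $q$, by graphs of mean curvature $h'$. The unit normal field of the foliation has divergence $h'$ and calibrates $\Om_i$.

Let $J_j$ minimize $\A^{h'}$ among the subsets of $\Om$ that agree with $I_j$ outside $B'=B_{\rho/2}(q)$. If $I_j$ is such a minimizer, take $J_j=I_j$. In either case $J_j\ne\Om$ and $\A^{h'}(J_j)\le\A^{h'}(\Om)$.

The two sheets meet in a null set, so every $J\subset\Om$ satisfies
\[
P(J;B)=P(J\cap\Om_1;B)+P(J\cap\Om_2;B).
\]
Hence $J_j\cap\Om_i$ minimizes $\A^{h'}$ in $B'$ among subsets of $\Om_i$. It minimizes among all competitors in $B'$ as well. To see this, note that by (\ref{E:sub}) and the minimality of $\Om_i$, intersecting a competitor with $\Om_i$ does not raise its energy.

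Any limit $J$ of the $J_j$ lies in $\Om$, agrees with $\Om$ outside $B'$, and has $\A^{h'}(J)\le\A^{h'}(\Om)$. By uniqueness, $J=\Om$. Theorem \ref{T:reg} now shows that, in a fixed cylinder about $q$ and for large $j$,
\[
J_j=\{z<u_1-w_{1,j}\}\cup\{z>u_2+w_{2,j}\},
\]
where $w_{i,j}\ge0$ and $w_{i,j}\to0$ smoothly.

\smallskip
\noindent\textbf{Step 2.} \emph{Restoring the touching point.}

Each $w_{i,j}$ is the difference of two solutions of the same equation. So it solves a uniformly elliptic linear equation with uniformly smooth coefficients. Put $s_j=w_{1,j}(0)+w_{2,j}(0)$. By the Harnack inequality and interior estimates, on a fixed disc $D$ about $0$ we have
\begin{equation}\label{E:harnack}
w_{1,j}+w_{2,j}\ge s_j/C,\qquad w_{i,j}+|\nabla w_{i,j}|\le Cs_j .
\end{equation}
Here and below, constants may depend on $\Om$ and $\ep$, but not on $j$.

Fix a closed disc $D'\subset D\setminus\{0\}$ on which $u_2-u_1>0$. Over $D'$, the function $e$ is bounded below in $\Om$ by a multiple of the vertical distance to the sheets. By (\ref{E:harnack}), the integral of $e$ over the part of $\Om\setminus J_j$ that lies over $D'$ is at least $c_1s_j^2$, with $c_1>0$.

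Let $\tau>0$. Since $n\ge2$, there is $\zeta\in C_c^\infty(D\setminus D')$ with $0\le\zeta\le1$, $\zeta=1$ near $0$, and $\int(\zeta^2+|\nabla\zeta|^2)\le\tau$. Let $\widetilde J_j$ be obtained from $J_j$ by replacing $w_{i,j}$ with $(1-\zeta)w_{i,j}$. The graphs bounding $J_j$ are critical for $\A^{h'}$. So Taylor's formula and (\ref{E:harnack}) give, for large $j$,
\[
\A^{h'}(\widetilde J_j)-\A^{h'}(J_j)\le C\sum_i\int\big(|\zeta w_{i,j}|^2+|\nabla(\zeta w_{i,j})|^2\big)\le C_1\tau s_j^2,
\]
with $C_1$ independent of $\tau$. Consequently
\[
\A^h(\widetilde J_j)-\A^h(\Om)=\A^{h'}(\widetilde J_j)-\A^{h'}(\Om)-\ep\int_{\Om\setminus\widetilde J_j}e\le C_1\tau s_j^2-\ep\int_{\Om\setminus\widetilde J_j}e .
\]
Fix $\tau<\ep c_1/C_1$. If $s_j>0$, the right side is negative. If $s_j=0$, then $\widetilde J_j=J_j\ne\Om$, and the right side is again negative because $e>0$ almost everywhere in $\Om$.

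The sets $\widetilde J_j\subset\Om$ converge to $\Om$ and agree with $\Om$ in a fixed ball about $q$. This contradicts Lemma \ref{L:pinned}.
\end{proof}

\subsection{Trapping a minimizer}

\begin{proof}[Proof of Theorem \ref{T:D}]
It remains to treat the case of a touching point $q$ as above. Fix $\ep>0$, let $h'=h+\ep e$, and take $\kappa<\vol(\Om)$ as in Lemma \ref{L:strict}. By compactness and lower semicontinuity, there is $\beta>0$ such that
\begin{equation}\label{E:wall}
\A^{h'}(I)\ge\A^{h'}(\Om)+3\beta\qquad\text{if }I\subset\Om\text{ and }\kappa/2\le\vol(\Om\setminus I)\le\kappa .
\end{equation}
Let $0<\eta\le\beta/(2\vol(M))$, and let $f\in C^\infty(M)$ satisfy
\begin{equation}\label{E:strip}
h'-2\eta<f<h'-\eta .
\end{equation}
This is an open condition on $f$. It is satisfied by $h+\ep e-\frac32\eta$, which is as close to $h$ as we like when $\ep$ and $\eta$ are small. We show that $\A^f$ has a nontrivial $r_k$-minimizer for large $k$.

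\smallskip
\noindent\emph{A supersolution.} By Proposition \ref{P:basins}(ii), $E_k^-$ lies in an $r_k$-supersolution $G_k\ne M$ for $\A^h$. The set $\{\ep e\ge\eta\}$ is a compact subset of the open set $\Om\setminus\{p_1,p_2,p_3\}$. For large $k$, the boundary $\partial E_k^-$ avoids a fixed neighborhood of it. Since $E_k^-\to\Om$, it is then contained in $E_k^-$, and hence in $G_k$. So $f\le h$ on $M\setminus G_k$. For $F\supset G_k$ it follows that
\[
\A^f(F)-\A^f(G_k)\ge\A^h(F)-\A^h(G_k).
\]
Thus $G_k$ is an $r_k$-supersolution for $\A^f$.

\smallskip
\noindent\emph{A subsolution.} Let $S_k$ minimize $\A^f$ among the sets $S\subset\Om\cap E_k^-$ with $\vol(\Om\setminus S)\le\kappa$. For large $k$ the set $\Om\cap E_k^-$ is a competitor. By (\ref{E:strip}), and by (\ref{E:approx}) with $I=\Om$,
\[
\A^{h'}(S_k)\le\A^f(S_k)\le\A^f(\Om\cap E_k^-)\le\A^{h'}(\Om\cap E_k^-)+\beta\le\A^{h'}(\Om)+2\beta
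\]
for large $k$. By (\ref{E:wall}), $\vol(\Om\setminus S_k)<\kappa/2$. In particular $S_k\ne\emptyset$. Once balls of radius $r_k$ have volume less than $\kappa/2$, every $r_k$-move of $S_k$ contained in $S_k$ is a competitor. So $S_k$ is an $r_k$-subsolution for $\A^f$.

\smallskip
Since $\emptyset\ne S_k\subset G_k\ne M$, Lemma \ref{L:sandwich} gives a nontrivial $r_k$-minimizer for $\A^f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}]
Let $\mO$ be the interior, in $C^\infty(M)$, of the set of functions $f$ for which $\A^f$ has a nontrivial $r$-minimizer for some $r>0$. Put
\[
\mS=\mO\cup\big(\mS_0\setminus\overline{\mO}\big).
\]
This set is open and dense, because $\mS_0$ is. Each $h\in\mO$ has an embedded $h$-boundary by Theorem \ref{T:reg}. For $h\in\mS_0\setminus\overline{\mO}$ the second alternative of Theorem \ref{T:D} fails, so the first one holds.
\end{proof}

\end{document}
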